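\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[subsubsection]{Definition}
\newtheorem{rem}[subsubsection]{Remark}
\newtheorem{exam}[subsubsection]{Example}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fitt}{Fitt}
\def\bbQ{{\mathbb Q}}
\def\bbA{{\mathbb A}}
\def\calO{{\mathcal O}}
\def\calB{{\mathcal B}}
\def\gX{{\mathfrak X}}
\def\gS{{\mathfrak S}}
\def\gU{{\mathfrak U}}
\def\wh{\widehat}

\begin{document}
\title{Polystable reduction over thick points and for rigid analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
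We prove that a smooth quasi-compact quasi-separated rigid space over any non-archimedean field of residue characteristic zero acquires a polystable formal model after a finite extension, and that a smooth family acquires one \'etale-locally on its base. The proof goes through a polystable reduction theorem over thick points, which holds as soon as the base is thicker than the singular locus.
\end{abstract}

\maketitle

\section{Introduction}

The polystable reduction conjecture predicts that a smooth quasi-compact quasi-separated (qcqs) rigid space has a polystable formal model after a finite extension of the ground field. We prove it in residue characteristic zero, together with its version for families. The valuation need not be discrete, the spaces need not be proper or algebraizable, and the base of a family may be singular or non-reduced.

Our route passes through schemes over thick points. Motzkin and Temkin \cite{MT} resolved generically smooth schemes over $k[\pi]/(\pi^n)$ by irreducible components of log smooth schemes. In \cite[\S1.1]{MT} they asked whether one can instead map a whole log smooth scheme properly onto the given one, and they expected a negative answer in general. We construct a polystable scheme with this property, under an assumption that plays the role of smoothness of the generic fiber, at the cost of extending the base and giving up part of the thickness. This one construction then serves all formal liftings at once.

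\subsection{Polystable models}
Let $k$ be a complete non-trivially real-valued non-archimedean field with ring of integers $k^\circ$. Semistable models exist after a finite extension for curves \cite{BL85}. They exist in every dimension if the valuation is discrete and the residue characteristic is zero, by \cite{KKMS} for schemes and \cite[Theorem~1.1.18]{Tem18} for formal schemes. For larger value groups semistability is too much to ask, and one has to allow the products of semistable singularities introduced by Berkovich \cite{Ber}. The resulting conjecture is discussed in \cite[Remark~3.4.2]{Tem17} and \cite[\S1.2]{ALPT}.

Two weaker statements were known. First, in any characteristic one obtains good models after replacing the space by an \'etale covering \cite{Tem17,Zav}. Second, in residue characteristic zero the conjecture holds for schemes of finite presentation over $k^\circ$. This follows from the relative desingularization of Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and the subdivision theorems of \cite{ALPT,ALT}, which complete the program of \cite{AK}. The non-archimedean questions of \cite[p.~364]{BLR} are named as a motivation in \cite[\S1.2.22]{ATW}, where the difficulty of extending the existence theorem beyond schemes is pointed out. To our knowledge, the conjecture has remained open for general rigid spaces over non-discretely valued fields, as has its relative form.

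\subsection{Main results}
Here is the absolute statement.

\begin{theor}\label{absth}
Assume that $k$ has residue characteristic zero. Let $X$ be a smooth qcqs rigid $k$-space and $\gX$ any formal model of $X$. Then for some finite extension $l/k$ the space $X\otimes_kl$ has a polystable formal model over $l^\circ$ which dominates $\gX\wh\otimes_{k^\circ}l^\circ$.
\end{theor}

It is the case of a one-point base in the next result, whose precise form is Theorem~\ref{mainth}.

\begin{theor}\label{relth}
Assume that $k$ has residue characteristic zero, and let $X\to S$ be a smooth morphism of qcqs rigid $k$-spaces. Then there is an \'etale covering $S'\to S$ with $S'$ affinoid such that $X\times_SS'\to S'$ has a polystable formal model $\gX'\to\gS'$.
\end{theor}

We state the result over thick points for local complete intersections; the general case is Theorem~\ref{thickth}.

\begin{theor}\label{lightth}
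Let $V\supset\bbQ$ be a $\pi$-adically complete valuation ring, $\pi\neq0$, with algebraically closed fraction field. Let $X$ be a flat local complete intersection of finite presentation and pure relative dimension $d$ over $V/(\pi^n)$. Assume that $\pi^h$ lies in the Jacobian ideal $\Fitt_d(\Omega_{X/V})$ for some $h<n$. Then there is a proper surjective morphism
$$X'\to X\otimes V/(\pi^{n-h})$$
which is an isomorphism over the smooth locus and whose source is polystable over $V/(\pi^{n-h})$. Moreover, every flat formal lifting of $X$ to $V$ has a polystable modification whose reduction modulo $\pi^{n-h}$ is $X'$.
\end{theor}

\begin{rem}
(i) No global lifting of $X$ is assumed to exist. The inequality $h<n$ cannot be relaxed, see Example~\ref{sharpexam}.

(ii) The deep input of this paper is the algebraic theorem of \cite{ATW,ALT}. Our contribution is the passage from it to thick and formal schemes. The idea of gluing functorial resolutions along Elkik's local algebraizations \cite{Elkik} comes from Temkin's work on quasi-excellent schemes, see \cite{Tem08,Tem18}. That vector fields lift to a functorial resolution of a variety is well known \cite{GKK}, and Bakker and Lehn \cite{BaL} use this to resolve locally trivial deformations. We use a relative form of the same principle.
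\end{rem}

\subsection{Outline of the paper}
A suitable model of a smooth rigid space is covered by completions of affine schemes, but its transition maps are transcendental. One would like to approximate them modulo $\pi^n$, descend everything to a finitely generated ring, and resolve there. This looks circular: the required accuracy $n$ seems to depend on the resolution, the resolution on the ring, and the ring on $n$. The way out is that an automorphism congruent to the identity is the exponential of a vector field, and hence lifts to the resolution however complicated the latter is. So $n$ can be fixed in advance.

Section~\ref{defectsec} introduces the invariant that governs $n$. In Section~\ref{algsec} we state the algebraic theorem and lift vector fields. The gluing is carried out in Section~\ref{thicksec} and applied to rigid spaces in Section~\ref{rigsec}. Section~\ref{complsec} contains consequences and discusses the limits of the method.

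\subsection{Conventions}\label{convsec}
All rings contain $\bbQ$ and come with an element $\pi$; only the ideal $(\pi)$ will matter. For rings and (formal) schemes, a subscript $n$ denotes reduction modulo $\pi^n$, and a hat denotes $\pi$-adic completion. A ring is {\em complete} if it is $\pi$-torsion free and $\pi$-adically complete and separated.

The letter $V$ always denotes a complete valuation ring, of any height, whose fraction field $V[1/\pi]$ is algebraically closed. Recall that a finitely generated $V[x_1,\dots,x_m]$-module without $V$-torsion is finitely presented \cite[Th\'eor\`eme~I.3.4.6]{RG}.

For a complete ring $R$, a {\em formal $R$-scheme} is a $\pi$-adic formal scheme $\gX$ such that each $\gX_n$ is flat and of finite presentation over $R_n$. Its structure sheaf has no $\pi$-torsion. A {\em modification} $\gX'\to\gX$ is a morphism which, locally on $\gX$, is the completion of a projective morphism of flat finitely presented $R$-schemes that is an isomorphism away from $V(\pi)$. Thus a modification is proper and induces an isomorphism of generic fibers.

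A scheme of finite presentation over a ring $R$ is {\em polystable} if \'etale-locally it is smooth over a finite product of $R$-schemes of the form
$$\Spec\big(R[t_0,\dots,t_r]/(t_0\cdots t_r-a)\big),\qquad a\in R.$$
The elements $a$ are called the parameters. Polystable formal $R$-schemes are defined in the same way, using the completions of these products.

\section{Algebras of finite defect}\label{defectsec}
This section collects the approximation results we need. They are variations on the methods of Tougeron and Elkik, with bounds improved by means of the exponential map.

\subsection{The defect}

\begin{defin}
An $R$-algebra $A$ has {\em defect at most $h$} if $A=P/I$, where $P=R[x_1,\dots,x_m]$ and $I$ is finitely generated, and there are $s_1,\dots,s_m\in I$ such that
\begin{equation}\label{defeq}
\sum_ls_l\,\partial_lf\equiv\pi^hf\pmod{I^2}\qquad\text{for all }f\in I.
\end{equation}
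\end{defin}

It suffices to check \eqref{defeq} on generators of $I$. Hence the condition is stable under base change and descends to a finitely generated subring of $R$. It says that multiplication by $\pi^h$ on $I/I^2$ factors through $d\colon I/I^2\to A^m$. Therefore a finitely presented $A$ has finite defect if and only if $A[1/\pi]$ is smooth over $R[1/\pi]$.

\begin{defin}
A finitely presented $V_n$-scheme has {\em defect at most $h$} if it is covered by open subschemes of the form $\Spec(A_n)$, where $A$ is a flat $V$-algebra of defect at most $h$ and $A[1/\pi]$ is equidimensional.
\end{defin}

\begin{exam}\label{lciexam}
A scheme $X$ as in Theorem~\ref{lightth} has defect at most $h$. Indeed, locally it is cut out by $r$ equations in $\bbA^{d+r}$. Lift them to a column $f$ of polynomials over $V$ and put $A=V[x]/(f)$. After inverting an element congruent to $1$ modulo $\pi$, which adds one variable and one equation, $A$ is flat of pure relative dimension $d$. Since $h<n$, we can also achieve in this way that $\pi^h$ lies in the ideal of $A$ generated by the maximal minors of the Jacobian matrix $J$. Cramer's rule gives a matrix $S$ with $JS\equiv\pi^h$ modulo $(f)$, and $s=Sf$ satisfies \eqref{defeq}.
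\end{exam}

\subsection{Derivations}

\begin{lem}\label{derlem}
(i) Let $A$ be an $R$-algebra of defect at most $h$. There are $R$-derivations $\xi_1,\dots,\xi_m$ of $A$ such that $\pi^h\xi=\sum_j\xi(x_j)\xi_j$ for every $R$-derivation $\xi$ from $A$ to an $A$-module.

(ii) Let $A$ be a flat finitely presented $V$-algebra. There are finitely many $V$-derivations of $A$ which generate the $C$-module $\Der_V(A,C)$ whenever $C$ is a complete $A$-algebra with each $C_n$ flat over $A_n$.
\end{lem}
\begin{proof}
(i) Put $\xi_j=\pi^h\partial_j-\sum_l\partial_j(s_l)\partial_l$. Applying $\partial_j$ to \eqref{defeq} shows that $\xi_j(I)\subseteq I$, so $\xi_j$ acts on $A$. For any $\xi$ we have
$$\sum_j\xi(x_j)\xi_j(x_l)=\pi^h\xi(x_l)-\xi(s_l)=\pi^h\xi(x_l).$$

(ii) Let $J\colon A^m\to A^r$ be the Jacobian matrix of a presentation, so that $\Der_V(A,C)$ is the kernel of $J$ on $C^m$. The image of $J$, and the quotient of its cokernel by the torsion, are finitely presented by \S\ref{convsec}. Hence $D=\ker(J)$ is finitely generated and the torsion of the cokernel is killed by some $\pi^e$.

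If $v\in A^m$ and $Jv=\pi^{e+1}w$, then $\pi^ew=Jv'$ for some $v'$, and $v-\pi v'\in D$. So the kernel of $J$ modulo $\pi^{e+1}$ lies in the image of $D+\pi A^m$. This kernel commutes with the flat base change $A_{e+1}\to C_{e+1}$. Thus any $v\in C^m$ with $Jv=0$ has the form $v_0+\pi v'$ with $v_0\in DC$. Then $Jv'=0$ because $C$ has no $\pi$-torsion. Iterating, and using that $C$ is complete and $D$ is finitely generated, we get $v\in DC$.
\end{proof}

\subsection{Lifting of isomorphisms}
Newton's method would prove the next lemma for $n>2h$. Replacing the linear correction by a flow gives the optimal range.

\begin{lem}\label{liftlem}
Let $R$ be complete, $A$ an $R$-algebra of defect at most $h$, $g\in A$, and $\Spf(C)$ a formal $R$-scheme. If $n>h$, then every $R$-isomorphism $\phi\colon A[1/g]_n\to C_n$ is congruent modulo $\pi^{n-h}$ to an $R$-isomorphism $\wh{A[1/g]}\to C$.
\end{lem}
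\begin{proof}
It suffices to find an isomorphism modulo $\pi^{2n-h}$ congruent to $\phi$ modulo $\pi^{n-h}$. Indeed, this step doubles $n-h$, so its iterates converge.

Localize $P$ and $I$ at a lift of $g$; the congruence \eqref{defeq} remains valid. Lift $\phi$ to $\Phi\colon P\to C$. Then $\Phi(I)\subseteq\pi^nC$ and $\Phi$ is surjective modulo $\pi^n$. So we can choose $u_l\in P$ with $\pi^n\Phi(u_l)\equiv\Phi(s_l)$ modulo $\pi^{2n}$. Put $\delta=\sum_lu_l\partial_l$. Applying $\Phi$ to \eqref{defeq} and dividing by $\pi^h$ gives
\begin{equation}\label{floweq}
\pi^{n-h}\Phi(\delta f)\equiv\Phi(f)\pmod{\pi^{2n-h}}\qquad\text{for }f\in I.
\end{equation}
In particular $\Phi(\delta f)\in\pi^hC$, that is, $\delta f\in I+\pi^hP$. So $\delta$ preserves the ideal $I+\pi^hP$, and $\Phi(\delta^ef)\in\pi^hC$ for all $e$.

Now consider the homomorphism $\Phi'=\Phi\circ\exp(-\pi^{n-h}\delta)$ from $P$ to $C$. In the series for $\Phi'(f)$ with $f\in I$, the first two terms cancel modulo $\pi^{2n-h}$ by \eqref{floweq}. All other terms are divisible by $\pi^{2(n-h)+h}=\pi^{2n-h}$. Thus $\Phi'$ induces a map $A[1/g]_{2n-h}\to C_{2n-h}$ congruent to $\phi$ modulo $\pi^{n-h}$. It is an isomorphism because it is one modulo $\pi$ and its target is flat over $R_{2n-h}$.
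\end{proof}

To make such isomorphisms algebraic we use Elkik's approximation theorem in its non-noetherian form.

\begin{theor}[{\cite{Elkik}, \cite[Proposition~5.4.21]{GR}}]\label{elkikth}
Let $A$ be an $R$-algebra of finite defect and $H$ a $\pi$-torsion free $R$-algebra which is henselian along $(\pi)$. For any $e$, every $R$-homomorphism $A\to\wh H$ is congruent modulo $\pi^e$ to an $R$-homomorphism $A\to H$.
\end{theor}

The cited result says that the $H[1/\pi]$-points of a smooth quasi-projective $H[1/\pi]$-scheme are dense in its $\wh H[1/\pi]$-points. Our formulation follows since $\wh H$ is open in $\wh H[1/\pi]$ and its preimage in $H[1/\pi]$ is $H$.

\subsection{Algebraization}
We need a special case of Elkik's algebraization theorem over valuation rings of arbitrary height, so we include a proof.

\begin{defin}
A formal $R$-scheme $\Spf(C)$ is {\em standard} if there is a column $f$ of $r$ elements of $P=R\langle x_1,\dots,x_m\rangle$ with the following properties. On complete $R$-algebras $D$, the algebra $C$ represents the functor $\{x\in D^m:f(x)=0\}$. The Jacobian matrix $J$ of $f$ satisfies $JS\equiv\pi^b$ modulo $(f)$ for some $b\ge0$ and some matrix $S$ over $P$.
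\end{defin}

This property is preserved by completed base change to any complete $R$-algebra.

\begin{lem}\label{alglem}
If $\Spf(C)$ is a standard formal $V$-scheme, then $C=\wh A$ for a flat $V$-algebra $A$ of finite defect with $A[1/\pi]$ equidimensional.
\end{lem}
\begin{proof}
Suppose that $g=f+\pi^eu$ with $u\in P^r$ and $e>2b$. Write $JSu=\pi^bu+Mf$ for a matrix $M$ over $P$, and let $\beta$ be the automorphism $x\mapsto x-\pi^{e-b}Su$ of $P$. By Taylor's formula,
$$\beta(g)\equiv(1-\pi^{e-b}M)f\pmod{\pi^{2e-2b}}.$$
Since $2e-2b>e$, we can repeat this with $(1-\pi^{e-b}M)^{-1}\beta(g)$ in place of $g$. In the limit we obtain $U\in\mathrm{GL}_r(P)$ and an automorphism $\alpha$ of $P$, congruent to the identity modulo $\pi^{b+1}$, such that $U\alpha(g)=f$.

Apply this to a column of polynomials $g\equiv f$ modulo $\pi^{2b+1}$. Let $A$ be the quotient of $V[x]/(g)$ by its torsion. It is flat and finitely presented. The algebra $\wh A$ represents the functor of solutions of $g=0$, so $\alpha$ identifies it with $C$.

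Under this identification the Jacobian matrix $J'$ of $g$ is congruent to $J$ modulo $\pi^{b+1}$. Hence $J'S$ is $\pi^b$ times an invertible matrix over $C$. If $N\subseteq A$ is the ideal of maximal minors of $J'$, it follows that $\pi^{rb}\in N\wh A$, and so $\pi^{rb}(1+\pi a)\in N$ for some $a\in A$. Inverting $1+\pi a$ does not change $\wh A$ and makes $A[1/\pi]$ smooth of pure dimension $m-r$.
\end{proof}

\section{Polystable reduction of schemes}\label{algsec}

\subsection{Functorial semistable reduction}
We use the following two results, for morphisms of fs log schemes of finite type over $\bbQ$ with log regular target $B$.

(A) \cite[Theorems~1.2.12 and 1.2.14]{ATW}. Let $Y\to B$ be generically log smooth, with $Y$ locally equidimensional and embeddable in a log smooth $B$-scheme. After a blowing up of $B$, which may enlarge its log structure and keeps it log regular, there is a blowing up $Y_{\rm res}\to Y$ such that $Y_{\rm res}\to B$ is log smooth. It is an isomorphism over the log smooth locus. Once the base is chosen, $Y_{\rm res}$ commutes with strict smooth morphisms $W\to Y$.

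(B) \cite[Theorems~2.7 and 4.4]{ALT}, see also \cite[Theorem~1.2.17]{ATW}. Let $Y\to B$ be log smooth. There are a smooth Deligne--Mumford stack $\calB$, obtained from $B$ by a subdivision and a root construction, and a projective subdivision of the saturated pullback of $Y$ which is semistable over $\calB$. The construction commutes with surjective strict smooth morphisms $W\to Y$.

We combine them as follows.

\begin{theor}\label{algth}
Let $\Lambda_0\subset V$ be a finitely generated $\bbQ$-subalgebra. Let $Y$ be a finite disjoint union of flat affine $\Lambda_0$-schemes of finite type with smooth equidimensional generic fibers. Then there are a smooth $\bbQ$-algebra $\Lambda$ with $\Lambda_0\subseteq\Lambda\subset V$ and a projective morphism $Z\to Y\otimes_{\Lambda_0}\Lambda$ such that:

(i) $Z$ is polystable over $\Lambda$, with non-zero parameters.

(ii) The morphism is an isomorphism over the locus where $Y$ is smooth over $\Lambda_0$.

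(iii) For any two smooth $\Lambda_0$-morphisms of finite type $p,q\colon W\to Y$, the pullbacks $p^*Z$ and $q^*Z$ are isomorphic over $W\otimes_{\Lambda_0}\Lambda$.
\end{theor}
\begin{proof}
Pull $Y$ back to a resolution of $\Spec(\Lambda_0)$, take trivial log structures, and apply (A) and then (B). We get a proper birational morphism $\calB\to\Spec(\Lambda_0)$ and a semistable $\calB$-stack projective over $Y\times_{\Lambda_0}\calB$.

Step (A) does not change the smooth locus. Over that locus the morphism to the base is strict. A semistable morphism maps cones onto cones, so the subdivision in (B) is trivial there. This gives (ii). For (iii), apply functoriality to the surjective smooth morphisms $(\mathrm{id},p)$ and $(\mathrm{id},q)$ from $Y\sqcup W$ to $Y$.

Finally, the fraction field of $V$ is algebraically closed. So $\Spec(V)\to\Spec(\Lambda_0)$ lifts to $\calB$ by the valuative criterion. Since $V$ is strictly henselian, it lifts further to a connected affine \'etale chart $\Spec(\Lambda)$ on which the boundary components are smooth and principal. The map $\Lambda\to V$ is injective because $\Lambda$ is a domain generically finite over $\Lambda_0$. Let $Z$ be the pullback to this chart. It is polystable, with the equations of the boundary components as parameters.
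\end{proof}

\subsection{Vector fields}

\begin{lem}\label{fieldlem}
In Theorem~\ref{algth}, every $\Lambda_0$-derivation $\xi$ of $\calO_Y$ lifts to a $\Lambda$-derivation of $\calO_Z$.
\end{lem}
\begin{proof}
By (ii), $\xi$ defines a vector field on the generic fiber of $Z\to\Spec(\Lambda)$, which is schematically dense. We must show that this field is regular on $Z$, and we may check this over an \'etale neighborhood of each closed point $y\in Y$.

Write $Y=\Spec(A)$ with $A=\Lambda_0[x]/I$, and let $\tau$ be the coordinate of $\bbA^1$. The homomorphism $\exp(\tau\xi)\colon A\to A[[\tau]]$ shows that the equations
$$f\big(x+\tau\xi(x)+\tau^2z\big)=0,\qquad f\in I,$$
have a solution $z$ in the completed local ring of $Y\times\bbA^1$ at $(y,0)$. By Artin approximation \cite{Artin} they have one on an \'etale neighborhood $W$ of this point. Thus, besides the projection $p\colon W\to Y$, we get a $\Lambda_0$-morphism $q\colon W\to Y$ with $q^*\equiv p^*\circ(1+\tau\xi)$ modulo $\tau^2$.

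The morphism $(q,\tau)\colon W\to Y\times\bbA^1$ of flat $\bbA^1$-schemes is \'etale on the fiber $T=V(\tau)$. After shrinking $W$ around $T$ it is \'etale, and so $q$ is smooth. Restrict the composition $p^*Z\simeq q^*Z\to Z$ to $\tau^2=0$. This gives a $\Lambda$-morphism
$$(T\times_YZ)\times\Spec\big(\bbQ[\tau]/(\tau^2)\big)\to Z$$
which equals $1+\tau\xi$ on the generic fiber. Modulo $\tau$ it is the projection, by density and separatedness. Hence it is a regular vector field on $T\times_YZ$ extending $\xi$.
\end{proof}

\section{Polystable reduction over thick points}\label{thicksec}

\subsection{Atlases}

\begin{defin}\label{atlasdef}
A {\em system of charts} of defect at most $h$ over a ring $R$ consists of the following $R$-schemes and morphisms of finite presentation, where $i,j$ run over a finite set:

(a) flat affine schemes $Y^i$ of defect at most $h$;

(b) polystable schemes $Z^i$ with projective morphisms $Z^i\to Y^i$ which are isomorphisms over the smooth locus of $Y^i$, in particular away from $V(\pi)$;

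(c) \'etale morphisms $p\colon W^{ij}\to Y^i$ and $q\colon W^{ij}\to Y^j$, with $W^{ij}$-isomorphisms $p^*Z^i\simeq q^*Z^j$.

Suppose that $R$ is complete. The system has {\em loss at most $c$} if for every affine open $\gU\subseteq\wh Y^i$ and every $R$-derivation $\xi$ of $\calO_\gU$, the derivation $\pi^c\xi$ lifts to the preimage of $\gU$ in $\wh Z^i$.

For $n>h$, an {\em atlas} of an $R_n$-scheme $X$ is such a system together with an open covering $X=\bigcup X^i$ and identifications $X^i=Y^i_n$, subject to the following condition: $p$ and $q$ induce the same morphism $W^{ij}_{n-h}\to X_{n-h}$, and this morphism is a finite disjoint union of open immersions with image $X^i\cap X^j$.
\end{defin}

Systems of charts are stable under arbitrary base change. Note that no cocycle condition is imposed on the correspondences $W^{ij}$.

\begin{prop}\label{atlasprop}
Let $X$ be a $V_n$-scheme of defect at most $h<n$. There are a smooth $\bbQ$-subalgebra $\Lambda\subset V$ containing $\pi$ and a system of charts of defect at most $h$ over $\Lambda$ such that:

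(i) Its base change to $V$ underlies an atlas of $X$.

(ii) Its base change to any complete $\Lambda$-algebra has loss at most $h$.

(iii) Its base change to any complete $V$-algebra has loss $0$.
\end{prop}
\begin{proof}
Step 1. {\em The correspondences.} Choose a finite covering by $X^i=Y^i_n$, with $Y^i=\Spec(A^i)$ as in the definition of the defect. Cover $X^i\cap X^j$ by finitely many open sets which are principal in both $X^i$ and $X^j$. Each of them has the form $\Spec(C_n)$ with $C=A^i[1/g]$, and its inclusion into $X^j$ is a map $\phi\colon A^j\to C_n$.

By Lemma~\ref{liftlem}, $\phi$ is congruent modulo $\pi^{n-h}$ to a map $A^j\to\wh C$. By Theorem~\ref{elkikth}, it is then congruent modulo $\pi^{n-h}$ to a map to the henselization of $C$ along $(\pi)$. This map factors through an \'etale $C$-algebra $C'$ with $C'_1=C_1$. The resulting morphism $\Spec(C')\to Y^j$ of flat finitely presented $V$-schemes is \'etale modulo $\pi$. Hence it is \'etale on a quasi-compact neighborhood of $V(\pi)$, by the fiberwise criterion. Let $W^{ij}$ be the disjoint union of these neighborhoods.

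Step 2. {\em The resolution.} By \cite[${\rm IV}$, \S\S8, 11.2, 17.7]{EGA} the following data descend to a finitely generated $\bbQ$-subalgebra $\Lambda_0\subset V$ containing $\pi$: the flat schemes $Y^i$ with the congruences \eqref{defeq}, the \'etale correspondences $W^{ij}$, and the derivations of $A^i$ given by Lemma~\ref{derlem}(ii). Apply Theorem~\ref{algth} to the disjoint union of the descended $Y^i$. This gives $\Lambda$ and a system of charts satisfying (i).

Step 3. {\em The loss.} By Lemma~\ref{fieldlem}, the derivations from both parts of Lemma~\ref{derlem} lift to $Z^i$. Let $R$ be a complete $\Lambda$-algebra and $\gU=\Spf(C)$ an open in the completion of $Y^i\otimes_\Lambda R$. An $R$-derivation $\xi$ of $C$ is determined by its values on the coordinates $x_l$. By Lemma~\ref{derlem}(i), $\pi^h\xi$ is therefore a $C$-linear combination of liftable derivations, and so it lifts. If $R$ is a $V$-algebra, then it is flat over $V$, and Lemma~\ref{derlem}(ii) gives the same conclusion for $\xi$ itself.
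\end{proof}

\subsection{Gluing}

\begin{prop}\label{glueprop}
Let $R$ be complete, and let $X$ be an $R_n$-scheme with an atlas of defect at most $h$ and loss at most $c$. Assume that $e=n-h-c$ is positive.

(i) The isomorphisms in Definition~\ref{atlasdef}(c) glue the schemes $Z^i_e$ to a polystable $R_e$-scheme $X'$ which is proper over $X_e$.

(ii) Every formal $R$-scheme $\gX$ with $\gX_n=X$ has a polystable modification $\gX'\to\gX$ whose reduction modulo $\pi^e$ is $X'\to X_e$.
\end{prop}
\begin{proof}
Step 1. {\em Lifts are unique.} The ideal of the diagonal in $Z^i\times_{Y^i}Z^i$ is of finite type and vanishes away from $V(\pi)$, so a power of $\pi$ kills it. Hence a morphism from a formal $R$-scheme to $\wh Y^i$ has at most one lift to $\wh Z^i$. In particular, existence of a lift is a local question.

Step 2. {\em An $R$-automorphism $\alpha$ of an open $\gU\subseteq\wh Y^i$ which is the identity modulo $\pi^{n-h}$ lifts to the preimage of $\gU$ in $\wh Z^i$, and the lift is the identity modulo $\pi^e$.} We may assume that $\gU$ is affine. The series $\log(\alpha)$ converges to an $R$-derivation of the form $\pi^{n-h}\xi$. Let $\xi'$ be a lift of $\pi^c\xi$. Since $e>0$, the series $\exp(\pi^e\xi')$ converges to an automorphism, and it lifts $\exp(\pi^{n-h}\xi)=\alpha$.

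Step 3. {\em The transition maps.} For an open $U\subseteq X^i\cap X^j$, let $\gU^i\subseteq\wh Y^i$ and $\gU^j\subseteq\wh Y^j$ be the corresponding open formal subschemes. Call an $R$-isomorphism $\gU^i\to\gU^j$ {\em close} if it induces the identity of $U_{n-h}$.

An \'etale morphism of formal schemes which is an open immersion modulo $\pi$ is an open immersion. So the definition of an atlas provides close isomorphisms $\wh q\circ\wh p^{-1}$ locally on $X^i\cap X^j$, and these lift to $\wh Z^i$ and $\wh Z^j$ by (c). Any other close isomorphism differs locally from one of them by an automorphism as in Step~2. Consequently every close isomorphism lifts, and the reduction of the lift modulo $\pi^e$ does not depend on the close isomorphism.

These reductions therefore patch to an isomorphism of $Z^i_e$ with $Z^j_e$ over all of $X^i\cap X^j$. The cocycle condition holds because a composition of close isomorphisms is close. This proves (i).

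Step 4. {\em Formal liftings.} Let $\gX^i\subseteq\gX$ be the affine open with underlying space $X^i$. Lemma~\ref{liftlem} gives isomorphisms $\psi^i\colon\gX^i\to\wh Y^i$ which agree with the given identifications modulo $\pi^{n-h}$. The transition maps $\psi^j\circ(\psi^i)^{-1}$ are close, so they lift by Step~3. The lifts satisfy the cocycle condition by Step~1. Hence the $\wh Z^i$ glue to a polystable modification of $\gX$, and its reduction is $X'$ by Step~3.
\end{proof}

\subsection{The reduction theorem}

\begin{theor}\label{thickth}
Let $X$ be a $V_n$-scheme of defect at most $h<n$. Then there is a proper surjective morphism $X'\to X_{n-h}$ such that:

(i) $X'$ is polystable over $V_{n-h}$, and the morphism is an isomorphism over the smooth locus.

(ii) If $R$ is a complete $V$-algebra and $\gX$ is a formal $R$-scheme with $\gX_n=X\otimes_VR$, then $\gX$ has a polystable modification $\gX'$ with $\gX'_{n-h}=X'\otimes_VR$.
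\end{theor}
\begin{proof}
Take the atlas of Proposition~\ref{atlasprop}, and apply Proposition~\ref{glueprop} with $c=0$ to it and to its base change to $R$. The gluing isomorphisms over $R$ are base changes of those over $V$. Each $Z^i\to Y^i$ is surjective over $V$, since it is proper and its image contains the dense generic fiber.
\end{proof}

Together with Example~\ref{lciexam}, this proves Theorem~\ref{lightth}.

\begin{exam}\label{sharpexam}
Let $h\ge1$ and $f=x^2-\pi^h$. The algebra $V[x]/(f)$ has defect at most $h$, as one sees by taking $s=xf/2$. Its reduction modulo $\pi^h$ also has the flat lifting $V[x]/(x^2)$, whose generic fiber is non-reduced and so has no polystable model. Thus the theorem fails for $n=h$.
\end{exam}

\section{Polystable reduction of rigid spaces}\label{rigsec}
Now $k$ is a non-archimedean field of residue characteristic zero, and $\pi\in k^\circ$ satisfies $0<|\pi|<1$. Admissible formal $k^\circ$-schemes are assumed quasi-compact. We view rigid spaces as adic spaces, so \'etale coverings are surjective on points of all heights.

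\subsection{Standard models}

\begin{lem}\label{stdlem}
Let $R\to C$ be a flat homomorphism of admissible $k^\circ$-algebras. Assume that its generic fiber is smooth and has a free module of relative differentials. Then $\Spf(C)$ is a standard formal $R$-scheme.
\end{lem}
\begin{proof}
Write $C=R\langle x\rangle/I$. After inverting $\pi$ the conormal sequence is split exact, so $(I/I^2)[1/\pi]$ is stably free. By adding variables which map to zero we make it free. Let $f_1,\dots,f_r\in I$ give a basis.

By Nakayama's lemma there is $u\in1+I[1/\pi]$ with $uI[1/\pi]\subseteq(f)$. Add a variable $y$ which maps to $1$, and the equation $f_{r+1}=\pi^a(uy-1)$, with $a$ large enough to clear denominators. Modulo $f_1,\dots,f_{r+1}$ and after inverting $\pi$, the element $u$ is a unit, whence $I=0$, $u=1$ and $y=1$. So these equations generate the new ideal after inverting $\pi$, and $C$ represents their solutions in complete $R$-algebras.

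They also generate the new conormal module, which is projective of rank $r+1$, and hence form a basis of it. Therefore their Jacobian matrix has a right inverse over $C[1/\pi]$. It remains to clear denominators.
\end{proof}

\subsection{The main result}

\begin{theor}\label{mainth}
Let $\gX\to\gS$ be a morphism of admissible formal $k^\circ$-schemes whose generic fiber $X\to S$ is smooth. Then there are an affine admissible $\gS'\to\gS$ whose generic fiber is an \'etale covering of $S$, a polystable formal $\gS'$-scheme $\gX'$, and a proper $\gS'$-morphism $\gX'\to\gX\times_\gS\gS'$ which is an isomorphism on generic fibers.
\end{theor}
\begin{proof}
Step 1. {\em Preparing the model.} Cover $X$ by finitely many affinoids on which $\Omega_{X/S}$ is free. After an admissible blowing up of $\gX$, this covering comes from an open covering of $\gX$ \cite[Lemma~4.4]{BL1}. By the flattening theorem \cite[Theorem~4.1]{BL2}, the strict transform of $\gX$ under a suitable admissible blowing up of $\gS$ is flat over it. Passing to the disjoint union of an affine covering of the base, we may assume that $\gS=\Spf(R)$ and that $\gX$ is a formal $R$-scheme. By Lemma~\ref{stdlem} it has a finite covering by standard affine opens.

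Step 2. {\em A geometric point of the base.} Fix a point $s\in S$ and a geometric point over it. Consider the filtered system of admissible $R$-algebras $R^\lambda$ which are models of affinoid \'etale neighborhoods $S^\lambda$ of this geometric point. The ring of power-bounded functions on an affinoid is the filtered union of its admissible models. So $\varinjlim R^\lambda$ is the \'etale stalk of $\calO_S^+$.

This stalk maps onto a valuation ring of an algebraic closure of the residue field of $s$, and the kernel is $\pi$-divisible; see \cite[\S2.5]{Huber}. Hence its completion is a ring $V$ as in \S\ref{convsec}, and
$$V_n=\varinjlim R^\lambda_n\qquad\text{for all }n.$$
By Lemma~\ref{alglem}, $\gX\wh\otimes_RV$ is covered by the completions of finitely many flat affine $V$-schemes with equidimensional generic fibers and of defect at most $h$, for some $h$. Put $n=2h+2$ and apply Proposition~\ref{atlasprop} to $\gX_n\otimes_RV$. We obtain a system of charts over a smooth $\bbQ$-algebra $\Lambda\subset V$.

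Step 3. {\em Spreading out.} For large $\lambda$ the map $\Lambda\to V_n$ factors through a map $\Lambda\to R^\lambda_n$ sending $\pi$ to $\pi$. Since $\Lambda$ is smooth over $\bbQ$ and $R^\lambda$ is complete, this lifts to $\Lambda\to R^\lambda$. The lift sends $\pi$ to a unit multiple of $\pi$, because $n\ge2$. So for $\mu\ge\lambda$ we get by base change a system of charts over $R^\mu$. Its defect is at most $h$, and so is its loss, by Proposition~\ref{atlasprop}(ii).

The composition $\Lambda\to R^\lambda\to V$ need not be the original embedding, but it agrees with it modulo $\pi^n$. This suffices, since the identifications and the condition which make a system of charts into an atlas involve only finitely presented schemes over $V_n$. By \cite[${\rm IV}$, \S8]{EGA} they descend to $R^\mu_n$ for large $\mu$. Thus $\gX_n\otimes_RR^\mu$ has an atlas of defect and loss at most $h$. As $n>2h$, Proposition~\ref{glueprop} gives a polystable modification of $\gX\wh\otimes_RR^\mu$.

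Step 4. {\em Conclusion.} The image of $S^\mu\to S$ is open and contains $s$. By quasi-compactness, finitely many such images cover $S$. Let $\gS'$ be the disjoint union of the corresponding $\Spf(R^\mu)$, and $\gX'$ the disjoint union of the modifications.
\end{proof}

This contains Theorem~\ref{relth}. If $S$ is a point, a component of the covering is given by a finite extension $l/k$, and base change to $l^\circ$ yields Theorem~\ref{absth}.

\section{Complements}\label{complsec}

\subsection{Homotopy types}
Berkovich showed that the analytic generic fiber of a polystable formal $k^\circ$-scheme with non-zero parameters deformation retracts onto a skeleton, which up to homeomorphism depends only on the special fiber \cite[Theorems~5.2 and 5.4]{Ber}. So the homotopy type can be read off from a fiber of explicit thickness.

\begin{cor}
Let $k$ be algebraically closed of residue characteristic zero, and let $X$ be a $k^\circ/(\pi^n)$-scheme of defect at most $h<n$. Then the Berkovich generic fibers of all flat formal liftings of $X$ to $k^\circ$ are homotopy equivalent.
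\end{cor}
\begin{proof}
By Theorem~\ref{thickth} they have polystable models with the same special fiber. The parameters are non-zero by Theorem~\ref{algth}(i).
\end{proof}

\subsection{Group actions}

\begin{prop}
In Theorem~\ref{thickth}, let a finite group $G$ act on $X$ over $V_n$. The construction can be made so that every $R$-automorphism of $\gX$ which agrees modulo $\pi^{n-h}$ with an element of $G$ lifts uniquely to $\gX'$.
\end{prop}
\begin{proof}
In Proposition~\ref{atlasprop} use charts indexed by pairs $(g,i)$, where $Y^{g,i}=Y^i$ and $Y^{g,i}_n$ is identified with $gX^i$ by means of $g$. Theorem~\ref{algth}(iii), applied to the inclusions of the copies of $Y^i$, lets us take $Z^{g,i}$ independent of $g$. If an automorphism $\gamma$ reduces to $g$, then $\psi^{gg',i}\circ\gamma\circ(\psi^{g',i})^{-1}$ is an automorphism of $\wh Y^i$ which is the identity modulo $\pi^{n-h}$. Steps 1 and 2 in the proof of Proposition~\ref{glueprop} show that $\gamma$ lifts uniquely.
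\end{proof}

\subsection{Artinian thick points}
Let $F$ be an algebraically closed field of characteristic zero and $V$ the completion of $\bigcup_rF[[\pi^{1/r}]]$. Theorem~\ref{lightth} and a limit argument give the following statement over the bases considered in \cite{MT}.

\begin{cor}
Let $X$ be a flat local complete intersection of finite type and pure relative dimension over $F[\pi]/(\pi^n)$, whose Jacobian ideal contains $\pi^h$ for some $h<n$. Then for some $r$ there is a polystable scheme over $F[\pi^{1/r}]/(\pi^{n-h})$ which maps properly onto the base change of $X$, isomorphically over its smooth locus.
\end{cor}

\begin{rem}
(i) The corollary does not cover schemes whose singular locus has the full thickness of the base. For this reason it does not settle the question on pluricanonical forms which motivated \cite{MT}.

(ii) Our modifications are proper and locally projective. We do not prove that they can be chosen to be global admissible blowings up.

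(iii) Residue characteristic zero is used both in Theorem~\ref{algth} and in exponentiating derivations. The conjecture in positive residue characteristic is not addressed here.
\end{rem}

\begin{thebibliography}{KKMS73}

\bibitem[AK00]{AK} D. Abramovich and K. Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[ALPT18]{ALPT} K. Adiprasito, G. Liu, I. Pak and M. Temkin, \emph{Log smoothness and polystability over valuation rings}, arXiv:1806.09168.

\bibitem[ALT18]{ALT} K. Adiprasito, G. Liu and M. Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[Art69]{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[ATW20]{ATW} D. Abramovich, M. Temkin and J. W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

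\bibitem[BaL22]{BaL} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022), 223--265.

\bibitem[Ber99]{Ber} V. Berkovich, \emph{Smooth $p$-adic analytic spaces are locally contractible}, Invent. Math. \textbf{137} (1999), 1--84.

\bibitem[BL85]{BL85} S. Bosch and W. L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. \textbf{270} (1985), 349--379.

\bibitem[BL93a]{BL1} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry I. Rigid spaces}, Math. Ann. \textbf{295} (1993), 291--317.

\bibitem[BL93b]{BL2} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry II. Flattening techniques}, Math. Ann. \textbf{296} (1993), 403--429.

\bibitem[BLR95]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{Formal and rigid geometry IV. The reduced fibre theorem}, Invent. Math. \textbf{119} (1995), 361--398.

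\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES, 1960--1967.

\bibitem[Elk73]{Elkik} R. Elkik, \emph{Solutions d'\'equations \`a coefficients dans un anneau hens\'elien}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{6} (1973), 553--603.

\bibitem[GKK10]{GKK} D. Greb, S. Kebekus and S. Kov\'acs, \emph{Extension theorems for differential forms and Bogomolov--Sommese vanishing on log canonical varieties}, Compos. Math. \textbf{146} (2010), 193--219.

\bibitem[GR03]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

\bibitem[Hub96]{Huber} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem[KKMS73]{KKMS} G. Kempf, F. Knudsen, D. Mumford and B. Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Math. 339, Springer, 1973.

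\bibitem[MT22]{MT} A. E. Motzkin and M. Temkin, \emph{Semistable reduction over thick log points}, arXiv:2204.09318.

\bibitem[RG71]{RG} M. Raynaud and L. Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Tem08]{Tem08} M. Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[Tem17]{Tem17} M. Temkin, \emph{Altered local uniformization of Berkovich spaces}, Israel J. Math. \textbf{221} (2017), 585--603.

\bibitem[Tem18]{Tem18} M. Temkin, \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018), 455--504.

\bibitem[Zav21]{Zav} B. Zavyalov, \emph{Altered local uniformization of rigid-analytic spaces}, arXiv:2102.04752.

\end{thebibliography}

\end{document}
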